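\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\date{}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf One-by-one nucleation of Ginzburg--Landau vortices}\\
\bigskip
{\bf Abstract}
\end{center}
We study the ground states of the two-dimensional Ginzburg--Landau functional as the coherence length $\eps$ tends to zero and the applied field rises above the first critical field. That vortices appear one after the other was known only as long as their number stays bounded. We prove that this continues up to $\delta|\log\eps|$ vortices, a number comparable with the field. There is a strictly increasing sequence of sharp critical fields, each of which adds exactly one zero, and we locate all of them up to a bounded error. This holds under the usual nondegeneracy assumption, in particular in convex domains. For fields of order $|\log\eps|$ at which the vortex region is smooth, we also find the number of vortices up to a bounded error. The main step is to compute, up to $O(1)$, the cost of one more vortex, by inserting it and displacing the others along a cone.

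\tableofcontents

\section{Introduction and result}
This paper is about the way in which vortices enter a type-II superconductor. In the physical picture the ground state acquires one vortex, then a second one, and so on, each at a critical field of its own. Our aim is to justify this picture through the whole passage from a {\em bounded} number of vortices to a {\em macroscopic} one.

We start by recalling the model. Let $\Omega\subset\mathbb R^2$ be bounded, smooth and simply connected. For an applied field $h\ge0$, the energy of $(u,A)\in H^1(\Omega;\mathbb C)\times H^1(\Omega;\mathbb R^2)$ is
\begin{equation}
G_h(u,A)=\frac12\int_\Omega|\nabla u-iAu|^2+(\curl A-h)^2+\frac{(1-|u|^2)^2}{2\eps^2}.
\end{equation}
A {\bf minimizer} always means a global minimizer of $G_h$, and its {\bf vortices} are the zeros of $u$. A zero is {\bf simple} if $\det\nabla u\ne0$ there. We put
\[
L=|\log\eps|,\qquad \cL=-\Delta+1 .
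\]
Let $\xi$ solve $\cL\xi=1$ in $\Omega$ with $\xi=0$ on $\partial\Omega$, and let $\xi_*=\max\xi\in(0,1)$. The first vortex appears near a maximum point of $\xi$, at $h=L/(2\xi_*)+O(1)$; see \cite{SSbook} for this and for general background.

\subsection{The mean-field droplet}
For $\theta>0$ let $U_\theta$ be the least supersolution of $\cL$ in $H^1_0(\Omega)$ lying above $\xi-\theta$. Set
\begin{equation}\label{eq:mf}
\zeta_\theta=U_\theta-\xi+\theta,\quad K_\theta=\{\zeta_\theta=0\},\quad
\sigma_\theta=\frac{1-\theta}{2\pi}\mathbf 1_{K_\theta}\,dx,\quad m(\theta)=\sigma_\theta(\Omega).
\end{equation}
By the theory of the obstacle problem, $U_\theta\in W^{2,q}$ for all $q<\infty$ and $\cL U_\theta=2\pi\sigma_\theta$. We call $K_\theta$ the {\bf droplet}. The mass $m$ vanishes for $\theta\ge\xi_*$ and is strictly decreasing on $(0,\xi_*]$. We denote its inverse by $\Theta$, so that $\Theta(0)=\xi_*$. A level $\theta<\xi_*$ is {\bf regular} if $K_\theta$ is the closure of a smoothly bounded open set.

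Sandier and Serfaty \cite{SS00} proved that for $h$ of order $L$ the vorticity of a minimizer is $h\sigma_{L/(2h)}$ to leading order. The finer results close to the first critical field are stated under the assumption
\begin{equation}\tag{H}
\text{$\xi$ has a unique maximum point $p$, and $D^2\xi(p)$ is negative definite.}
\end{equation}
If $\Omega$ is convex then (H) holds \cite{CF,SSbook}. In that case the droplets are convex \cite{DM}, so every level in $(0,\xi_*)$ is regular \cite{Caf}.

\subsection{Successive critical fields: the growth of the vortex cluster}
For each {\em fixed} $n$, the range of fields in which minimizers have $n$ vortices is known up to transition windows of width $o(1)$. This goes back to Serfaty \cite{Se} and is proved under (H) in \cite[Ch.~12]{SSbook}. When the number $n$ diverges, it is known to leading order \cite[Chs.~7, 9]{SSbook}, and the minimal energy is known up to $o(n)$ \cite{SS12}. Such an expansion cannot decide the exact number: the cost of $k$ surplus vortices is quadratic in $k$, so an uncertainty of roughly $\sqrt n$ remains. Contreras and Jerrard \cite{CJ} constructed {\em local} minimizers with a prescribed, very large number of vortices and expressed their energy up to $o(1)$ through a point-vortex energy. They leave global minimizers aside.

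Several questions were thus left open. Do the vortices still enter singly once there are many of them? How many are there at a given field? And are the transitions sharp, given that the known results provide transition intervals and not critical values (as pointed out in \cite{SS12})? We answer them as follows.

\begin{theorem}\label{thm:main}
Assume {\rm(H)}. There is $\delta>0$ such that for all small $\eps$ there are numbers
\[
0=H_0<H_1<\dots<H_{\bar n+1},\qquad \bar n=\lfloor\delta L\rfloor,
\]
with the following property. If $0\le n\le\bar n$ and $H_n<h<H_{n+1}$, then every minimizer of $G_h$ has exactly $n$ zeros, all simple and of degree $+1$. Uniformly in $\eps$ and in $1\le n\le\bar n$,
\begin{align}
H_n\,\Theta\Big(\frac{n-1}{H_n}\Big)&=\frac L2-\frac14\log n+O(1),\label{eq:Hn}\\
H_{n+1}-H_n&=\frac1{2\xi_*}\log\frac Ln+O(1).\label{eq:gap}
\end{align}
\end{theorem}

\begin{theorem}\label{thm:count}
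Fix $\Lambda\ge1/\xi_*$, let $\eps$ be small and let $L/2\le h\le\Lambda L$. Put
\[
\theta_h=\frac1{2h}\log\frac1{\eps\sqrt h}.
\]
Let $N$ be the number of zeros of a minimizer of $G_h$.
\begin{enumerate}
\item[\rm(a)] All the zeros are simple and of degree $+1$, and $N=h\,m(\theta_h)+O(\log L)$.
\item[\rm(b)] Uniformly for $\theta_h$ in a compact set of regular levels,
\begin{equation}\label{eq:count}
N=h\,m(\theta_h)+O(1).
\end{equation}
Under {\rm(H)} this also holds uniformly for $\theta_h\ge\xi_*-\delta$, with some $\delta>0$. In a convex domain it therefore holds uniformly for $L/2\le h\le\Lambda L$.
\end{enumerate}
\end{theorem}

\begin{remark}
Equation \eqref{eq:Hn} determines $H_n$ up to $O(1)$. Expanding $\Theta$ gives $2\xi_*H_n=L+(n-1)\log(L/n)+O(n)$, which agrees with the known values for fixed $n$. The order of the error in \eqref{eq:count} cannot be improved, because $N$ is an integer.
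\end{remark}

We never expand the minimal energy of $n$ point vortices. We estimate its {\em increments} directly (Proposition \ref{prop:incr}). Adding a vortex while keeping the others fixed overestimates the increment by $\frac14\log n$, and we recover this amount by letting the others recede. Section \ref{sec:GL} reduces the Ginzburg--Landau problem to point vortices, and Section \ref{sec:end} completes the proofs.

\section{Equilibrium measure in the mean-field problem}
We fix $\Lambda\ge1/\xi_*$ and set
\[
\theta_0=\frac1{16\Lambda},\qquad \Omega_0=\{\xi\ge\theta_0\}.
\]
The constants $c,C$ depend only on $\Omega$, on $\Lambda$ and on the number $b$ of Definition \ref{def:adm}.

Let $g$ be the Dirichlet Green function, $\cL_xg(x,y)=2\pi\delta_y$. We write it in two ways,
\begin{equation}\label{eq:g}
g(x,y)=-\log|x-y|+S(x,y)=\Gamma(x-y)-\tilde g(x,y).
\end{equation}
Here $\Gamma$ is the decaying fundamental solution in the plane, and $\tilde g$ is smooth in $\Omega\times\Omega$ and is annihilated by $\cL$ in each variable. The function $S$ is bounded on $\Omega\times\Omega_0$. Everywhere we have $0<g\le C-\log|x-y|$ and $|\nabla_xg|\le C/|x-y|$. For a measure $\mu$ put
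\[
U^\mu=\int g(\cdot,y)\,d\mu(y),\qquad \|\mu\|^2=\int U^\mu d\mu .
\]

A compact set $F\subset\Omega$ carries a capacitary measure $\omega_F$, of mass $\capa F$. Its potential is at most $1$ in $\Omega$ and equals $1$ quasi-everywhere on $F$. Hence for $\mu\ge0$
\begin{equation}\label{eq:mass}
\int U^\mu d\omega_F\le\mu(\Omega),
\end{equation}
with equality if $\mu$ has bounded density and is carried by $F$. Also, $1/\capa F$ is the least value of $\|\mu\|^2$ among probability measures on $F$.

\begin{lemma}\label{lem:m}
For $0<\theta<\theta'$ we have $K_\theta\subset\{\xi\ge\theta\}$, $\sigma_\theta\ge\sigma_{\theta'}$ and
\[
\capa K_{\theta'}\le\frac{m(\theta)-m(\theta')}{\theta'-\theta}\le\capa K_\theta .
\]
In particular $m$ is Lipschitz on $[\theta_0,\infty)$.
\end{lemma}
\begin{proof}
The first claim follows from $U_\theta\ge0$. Since $U_{\theta'}+\theta'-\theta$ is a nonnegative supersolution above $\xi-\theta$, we have $\zeta_\theta\le\zeta_{\theta'}$. So $K_{\theta'}\subset K_\theta$ and $\sigma_\theta-\sigma_{\theta'}\ge0$. The potential of this measure is at most $\theta'-\theta$, with equality on $K_{\theta'}$. Now apply \eqref{eq:mass} with $F=K_{\theta'}$ and with $F=K_\theta$.
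\end{proof}

The next definition lists all that we need to know about the shape of the droplet.

\begin{definition}\label{def:adm}
An interval $T\subset(0,m(2\theta_0)]$ is {\bf admissible} if there is $b\in(0,\frac12]$ such that for each $t\in T$, with $\ell=\sqrt t$, $K=K_{\Theta(t)}$ and $\zeta=\zeta_{\Theta(t)}$,
\begin{enumerate}
\item[\rm(G1)] $\operatorname{diam}K\le\ell/b$;
\item[\rm(G2)] for each $z\in K$ there is a unit vector $e$ such that $B(z+\tau e,b\tau)\subset K$ for $0<\tau\le b\ell$;
\item[\rm(G3)] $\zeta\ge b\dist(\cdot,K)^2$ in $\Omega$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:geo}
If $\theta>2\theta_0$ is regular, then $m(\theta)$ has an admissible neighborhood. Under {\rm(H)} some interval $(0,t_0]$ is admissible, and $K_{\Theta(t)}\subset B(p,C\sqrt t)$ for $t\le t_0$.
\end{lemma}

This is proved in Appendix \ref{app}. For $t$ in an admissible interval, (G1) and $|K|\ge2\pi t$ give $1/\capa K=\frac12\log(1/t)+O(1)$. By Lemma \ref{lem:m}, $\Theta$ is locally Lipschitz there, and
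\begin{equation}\label{eq:Theta}
-\Theta'(t)=\tfrac12\log(1/t)+O(1)\qquad\text{for a.e. }t\in T .
\end{equation}

\section{The variational problem for point vortices}
For $a=(a_1,\dots,a_n)\in\Omega_0^n$ define
\[
W(a)=\sum_{i<j}g(a_i,a_j)+\sum_iV(a_i),\qquad V(x)=\tfrac12S(x,x)-h\xi(x),
\]
and let $W_n=\min_{\Omega_0^n}W$, with $W_0=0$. Each vortex will also have a core energy $2\pi\lambda$, where
\[
\lambda=\frac L2+\frac\gamma{2\pi}
\]
and $\gamma$ is the constant of Theorem \ref{thm:JS}. We put $e_*=\min_{n\ge0}(n\lambda+W_n)$. The minimum exists because $g\ge c$ on $\Omega_0\times\Omega_0$.

Except in Corollary \ref{cor:rough}, $h$ is any sufficiently large number in this section. The microscopic length is $s=h^{-1/2}$. Fix a smooth radial probability density $\varphi$ with compact support in the open unit disc, and put $\varphi_s=s^{-2}\varphi(\cdot/s)$. To a configuration we attach
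\[
\nu=\sum_i\delta_{a_i},\quad \nu_s=\nu*\varphi_s,\quad Y_i=\sum_{j\ne i}g(\cdot,a_j),\quad w_i=Y_i(a_i)-h\xi(a_i).
\]
By \eqref{eq:g} and the mean value property for $\cL$, we have $U^{\nu_s}=U^\nu*\varphi_s$ at distance more than $s$ from $\partial\Omega$. The potential of $\delta_{a_i}*\varphi_s$ equals $(1+O(s^2))g(\cdot,a_i)$ outside $B(a_i,s)$, and it equals $-\log(s+|\cdot-a_i|)+O(1)$ throughout $\Omega$.

\subsection{Separation and a first count}
The first lemma uses an averaging argument of Lieb, in the way of \cite{RNS,CJ}.

\begin{lemma}\label{lem:sep}
Let $W(a)=W_n$, and suppose that $\xi(a_i)\ge\frac32\theta_0$ and $w_i\le0$ for all $i$. Then $|a_i-a_j|\ge cs$ for $i\ne j$, and
\begin{align}
U^{\nu_s}-h\xi&\le w_i+\log(1/s)+C\quad\text{on }\overline B(a_i,s),\label{eq:up}\\
U^\nu(x)&=U^{\nu_s}(x)+\log^+\frac{s}{\min_i|x-a_i|}+O(1)\quad\text{in }\Omega.\label{eq:smear}
\end{align}
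\end{lemma}
\begin{proof}
By minimality, $F=Y_i+V-Y_i(a_i)-V(a_i)$ is nonnegative on $B(a_i,2s)$. We take means over this disc. Since $Y_i$ is a supersolution and $0\le Y_i(a_i)\le h$, its mean is at most $(1+Cs^2)Y_i(a_i)\le Y_i(a_i)+C$. In the same way, the mean of $Y_i-g(\cdot,a_j)$ exceeds its value at $a_i$ by at most $C$. The mean of $g(\cdot,a_j)$ is at most $\log(1/s)+C$, and the mean of $V$ is $V(a_i)+O(1)$. It follows that $g(a_i,a_j)\le\log(1/s)+C$, which is the separation.

It also follows that the mean of $F$ is at most $C$. As $F\ge0$, we get $F*\varphi_s\le C$ on $\overline B(a_i,s)$, and this gives \eqref{eq:up}. Finally, by separation $\nu_s$ has density $O(h)$, so $s^2U^{\nu_s}\le C$. Then \eqref{eq:smear} follows from the description of the potential of $\delta_{a_i}*\varphi_s$.
\end{proof}

\begin{corollary}\label{cor:rough}
Let $\eps$ be small, $0\le h\le\Lambda L$ and $n\lambda+W_n\le e_*+1$. If $n\ge1$, then $h\xi_*\ge\lambda-C$, so that $h>L/2$, and the minimizers of $W$ on $\Omega_0^n$ are $cs$-separated. If $h\ge L/2$, then $n=h\,m(L/(2h))+O(\log L)$.
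\end{corollary}
\begin{proof}
Let $W(a)=W_n$. Removing $a_i$ shows that $w_i\le C-\lambda$. Thus $h\xi(a_i)\ge\lambda-C$, and Lemma \ref{lem:sep} applies. Put $h\theta^-=\lambda-\frac12\log h-C$ and $h\theta^+=\lambda+C$. By \eqref{eq:up},
\[
U^{\nu_s}\le h(\xi-\theta^-)\le hU_{\theta^-}\quad\text{on }\supp\nu_s .
\]
Adding a point shows that $U^\nu\ge h(\xi-\theta^+)$ on $\Omega_0$, so $U^\nu\ge hU_{\theta^+}$ on $K_{\theta^+}$. By \eqref{eq:mass} we get $hm(\theta^+)\le n\le hm(\theta^-)$, and $m$ is Lipschitz.
\end{proof}

\subsection{Comparison with the droplet}
Fix an admissible interval $T$. Let $n/h\in T$ and $W(a)=W_n$. We compare $\nu$ with the mean-field measure of the same mass. With $\theta=\Theta(n/h)$ we write
\[
K=K_\theta,\quad \zeta=\zeta_\theta,\quad \sigma=h\sigma_\theta=\rho\mathbf 1_K\,dx,\quad c_n=h\,\Theta(n/h),\quad \ell=s\sqrt n .
\]
The constant density $\rho$ is comparable with $s^{-2}$, and $U^\sigma-h\xi=h\zeta-c_n$. Put
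\[
\eta=\nu-\sigma,\quad \Psi=U^\eta,\quad \Psi^s=U^{\nu_s}-U^\sigma,\quad \psi_i=w_i+c_n+\log(1/s).
\]

\begin{lemma}\label{lem:pot}
The hypotheses of Lemma \ref{lem:sep} hold, and so do the following.
\begin{enumerate}
\item[\rm(a)] For every $i$ we have $\dist(a_i,K)\le Cs$, and
\[
|\Psi^s(x)-\psi_i|\le\log(1+|x-a_i|/s)+C\qquad\text{if }\dist(x,\partial\Omega)>s .
\]
\item[\rm(b)] If $F$ is Lipschitz and supported in $B(a_i,R)\cap\Omega_0$, with $2s\le R\le C$, then
\[
\Big|\int F\,d\eta\Big|\le C\,s\,\|\nabla F\|_\infty\,(R/s)^2\log(R/s).
\]
\item[\rm(c)] Every point of $K$ is within $Cs$ of some $a_i$. Moreover $\min_i\psi_i\le C$ and $\max_i\psi_i\ge-C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\Psi_i=Y_i-U^\sigma$. Moving $a_i$ to a point of $K$ does not lower $W$, so
\begin{equation}\label{eq:min}
w_i+c_n=\Psi_i(a_i)+h\zeta(a_i)\le\min_K\Psi_i+C .
\end{equation}
By \eqref{eq:mass}, $\int\Psi_i\,d\omega_K\le-1$, so $\min_K\Psi_i<0$. Now $\Psi_i$ is a supersolution off $K$ and vanishes on $\partial\Omega$. Hence $\Psi_i\ge\min_K\Psi_i$ in $\Omega$, and \eqref{eq:min} gives $h\zeta(a_i)\le C$. By (G3) we get $\dist(a_i,K)\le Cs$. We also get $\xi(a_i)\ge\theta-C/h$ and $w_i\le C-c_n<0$, so Lemma \ref{lem:sep} applies.

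Adding $g(\cdot,a_i)$ to the inequality $\Psi_i\ge w_i+c_n-C$, we find
\begin{equation}\label{eq:low}
\Psi(x)\ge\psi_i-\log(|x-a_i|/s)-C .
\end{equation}
Since $|\Delta U^\sigma|\le Ch$, we have $\Psi*\varphi_s=\Psi^s+O(1)$. So \eqref{eq:low} gives the lower bound in (a).

By \eqref{eq:smear}, $\Psi^s(a_i)=\psi_i+O(1)$. The lower bound with index $j$, taken at $x=a_i$, therefore yields $\psi_j\le\psi_i+\log(1+|a_i-a_j|/s)+C$. By \eqref{eq:up} and $\zeta\ge0$,
\begin{equation}\label{eq:updisc}
\Psi^s\le\psi_j+C\quad\text{on }\overline B(a_j,s).
\end{equation}
Consequently
\[
\Psi^s+U^{\delta_{a_i}*\varphi_s}\le\psi_i+\log(1/s)+C\quad\text{on }K'=\bigcup_j\overline B(a_j,s).
\]
The left side is a subsolution off $K'$ and vanishes on $\partial\Omega$. By \eqref{eq:mass} its integral against $\omega_{K'}$ is at least $1$, so its maximum on $K'$ is positive. The inequality thus extends to $\Omega$, which completes (a).

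Likewise $\int\Psi^sd\omega_{K'}\ge0$, so \eqref{eq:updisc} gives $\max_j\psi_j\ge-C$. By \eqref{eq:min}, $\max_j\psi_j\le\log(1/s)+C$. Hence $|\Psi^s|\le C\log h$ wherever (a) applies.

(b) Let $F_s=F*\varphi_s$. By separation $|\eta|(B(a_i,2R))\le C(R/s)^2$. So, within the stated error, we may replace $\int F\,d\eta$ by
\[
\int F_s\,d(\nu_s-\sigma)=-\frac1{2\pi}\int(\Psi^s-\psi_i)\Delta F_s+\frac1{2\pi}\int\Psi^sF_s .
\]
In the first integral use (a) and $|\Delta F_s|\le C\|\nabla F\|_\infty/s$. In the second use $|F_s|\le C\|\nabla F\|_\infty$ and $\log h\le C/s$.

(c) Let $x\in K$, let $a_i$ be a nearest point, and suppose $d=|x-a_i|\ge s$. By (a) and (G1), $d\le C\ell$. By (G2), $K\cap B(x,d)$ contains a disc of radius $cd$. Applying (b) to a bump function on this disc gives $(d/s)^2\le C(d/s)\log(2d/s)$. So $d\le Cs$. Finally $\int\Psi\,d\omega_K\le0$ by \eqref{eq:mass}, so $\Psi(x)\le0$ at some $x\in K$. By \eqref{eq:low}, $\psi_i\le C$ for a point $a_i$ nearest to this $x$.
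\end{proof}

\subsection{Adding and removing a vortex}
Suppose now that $n\ge1$ and
\begin{equation}\label{eq:range}
\Big[\frac{n-1}h,\frac{n+1}h\Big]\subset T\cup\{0\}.
\end{equation}
Integrating \eqref{eq:Theta}, we have
\begin{equation}\label{eq:cn}
c_{k-1}-c_k=\tfrac12\log(h/k)+O(1)\qquad\text{for }k=n,\ n+1 .
\end{equation}

\begin{proposition}\label{prop:incr}
Under \eqref{eq:range},
\begin{equation}\label{eq:incr}
W_n-W_{n-1}=-c_{n-1}-\tfrac14\log n+O(1).
\end{equation}
Moreover $|\Psi^s|\le C$ in $\Omega$ whenever $W(a)=W_n$.
\end{proposition}

Displacing a Coulomb gas by a smooth vector field is a standard device for studying its fluctuations; see \cite{LS}. Our field carries one unit of charge from the microscopic scale to the scale of the droplet, and it may start at the boundary of the droplet.

\begin{proof}
In Steps 1--3 we use only $n/h\in T$. Let $W(a)=W_n$ and fix any index $k$.

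{\em Step 1: the displacement.} Take $z\in K$ with $|z-a_k|\le Cs$, and take $e$ from (G2). Let $M$ be a large constant, $\tau_0=Ms$ and $\tau_1=b\ell$. Suppose first that $\tau_1>\tau_0$, and define
\[
f_\tau(x)=\varphi_{b\tau}(x-z-\tau e),\qquad
v(x)=\frac{x-z}\rho\int_{\tau_0}^{\tau_1}f_\tau(x)\frac{d\tau}\tau,\qquad f=f_{\tau_0}-f_{\tau_1}.
\]
The $f_\tau$ are dilates of each other about $z$, so $\operatorname{div}(\rho v)=f$. The field $v$ is smooth, has compact support in the interior of $K$, and vanishes on $B(z,Ms/2)$. With $r(x)=Ms+|x-z|$ we have
\begin{equation}\label{eq:v}
|\nabla^jv|\le\frac{Cs^2}{r^{1+j}}\quad(j\le2),\qquad
|v(x)-v(y)|\le\frac{Cs^2}{r(x)r(y)}|x-y|,
\end{equation}
with $C$ independent of $M$. For the second bound, let $r(x)\le r(y)$. Use the case $j=1$ if $|x-y|\le r(x)/2$. Otherwise $|x-y|\ge r(y)/3$, and the case $j=0$ suffices.

Fix $M\ge8$ so large that $v$ is $\frac12$-Lipschitz, $|v|\le s$ and $|a_k-z|\le Ms/8$. From now on constants may depend on $M$. Put $a_i^\pm=a_i\pm v(a_i)\in\Omega_0$, and note that $a_k^\pm=a_k$. We shall prove that
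\begin{align}
W(a^\pm)&=W_n+\tfrac14\log n+O(1),\label{eq:cost}\\
\sum_{i:\,v(a_i)\ne0}\big(g(y,a_i^\pm)-g(y,a_i)\big)&=\mp\tfrac12\log n+O(1),\qquad y\in B(z,Ms/4).\label{eq:gain}
\end{align}
If $\tau_1\le\tau_0$, then $n$ is bounded and both statements hold with $v=0$.

{\em Step 2: proof of \eqref{eq:gain}.} For $R=2^jMs\le C$, $j\ge0$, choose functions $0\le\chi_R\le1$ supported in $\Omega_0\cap\{R/2\le r\le2R\}$, with $|\nabla\chi_R|\le C/R$ and $\sum_R\chi_R=1$ on $\{\xi\ge\frac32\theta_0\}$. Lemma \ref{lem:pot}(b) gives the implication
\begin{equation}\label{eq:test}
|F|+r|\nabla F|\le\frac{Cs^2}{r^2}\text{ on }\Omega_0\quad\Longrightarrow\quad
\Big|\int F\,d\eta\Big|\le C\sum_R\frac sR\log\frac Rs\le C .
\end{equation}
We have $U^{f_\tau}=-\log(\tau+|\cdot-z|)+O(1)$ and $\log(\tau_1/\tau_0)=\frac12\log n+O(1)$. Hence
\begin{equation}\label{eq:f}
U^f(y)=\tfrac12\log n+O(1),\qquad \|f\|^2=\tfrac12\log n+O(1).
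\end{equation}
By separation, $\sum_i(s/r(a_i))^q\le C$ for $q\ge3$. On $\supp v$ we have $|x-y|\ge r(x)/6$. So by Taylor's formula the left side of \eqref{eq:gain} is $\pm\int F\,d\nu+O(1)$, where $F(x)=v(x)\cdot\nabla_xg(x,y)$. This $F$ satisfies \eqref{eq:test}, and $\int F\,d\sigma=-U^f(y)$. Now \eqref{eq:f} gives \eqref{eq:gain}.

{\em Step 3: proof of \eqref{eq:cost}.} Consider $W(a+\tau v(a))$ for $|\tau|\le1$. Its first derivative vanishes at $\tau=0$, because $a$ is an interior minimizer. By \eqref{eq:g} and \eqref{eq:v}, its third derivative is bounded by
\[
C\sum_{i,j}\Big(\frac{s^2}{r(a_i)r(a_j)}\Big)^3+C(n+h)\sum_i|v(a_i)|^3\le C .
\]
The terms $\frac12S(a_i,a_i)$ contribute at most $Cns^2\le C$ to the second derivative. Thus $W(a^\pm)=W_n+\frac12Q(\nu)+O(1)$, where
\begin{align*}
Q(\mu)&=\frac12\iint B\,d\mu\,d\mu-h\int D^2\xi[v,v]\,d\mu,\\
B(x,y)&=\frac{d^2}{d\tau^2}\Big|_{\tau=0}g\big(x+\tau v(x),y+\tau v(y)\big),\qquad B(x,x)=0 .
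\end{align*}
For $x\ne y$ in $\Omega_0$ with $r(x)\le4r(y)$, \eqref{eq:g} and \eqref{eq:v} give
\begin{equation}\label{eq:B}
|B(x,y)|+|x-y|\,|\nabla_yB(x,y)|\le\frac{Cs^4}{r(x)^2r(y)^2}.
\end{equation}
(For the part coming from $\tilde g$, use $r\le C$.) We expand
\begin{equation}\label{eq:Q}
Q(\nu)=Q(\sigma)+\int\beta\,d\eta+\frac12\iint B\,d\eta\,d\eta,
\end{equation}
with $\beta=\int B(\cdot,y)\,d\sigma(y)-hD^2\xi[v,v]$, and treat the three terms in turn.

Let $\sigma^\tau$ be the image of $\sigma$ under $\mathrm{id}+\tau v$. Near $\supp v$, both the density of $\sigma$ and the function $U^\sigma-h\xi$ are constant. So $\sigma^\tau-\sigma$ is smooth and supported in $\supp v$, and its first two derivatives at $\tau=0$ are
\[
\dot\sigma=-f,\qquad \ddot\sigma=\rho\sum_{j,l}\partial_j\partial_l(v_jv_l).
\]
Since $\int\ddot\sigma=0$, we obtain
\begin{align*}
Q(\sigma)&=\frac{d^2}{d\tau^2}\Big|_{\tau=0}\Big(\tfrac12\|\sigma^\tau\|^2-h\int\xi\,d\sigma^\tau\Big)=\|f\|^2,\\
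\beta(x)&=\frac{d^2}{d\tau^2}\Big|_{\tau=0}(U^{\sigma^\tau}-h\xi)(x+\tau v(x))=-2v\cdot\nabla U^f(x)+U^{\ddot\sigma}(x).
\end{align*}

On $\Omega_0$ we have $|\nabla^jU^f|\le Cr^{-j}$ for $j=1,2$. So $v\cdot\nabla U^f$ satisfies \eqref{eq:test}. Next,
\[
\int U^{\ddot\sigma}d\eta=\int(\Psi-\psi_k)\,\ddot\sigma=O(1),
\]
by Lemma \ref{lem:pot}(a), by \eqref{eq:smear} and by $|\ddot\sigma|\le Cs^2r^{-4}$. Hence $\int\beta\,d\eta=O(1)$.

For the last term of \eqref{eq:Q}, take $R'\le R$ and $x\in\supp\chi_{R'}$, and set $q=s^4/(RR')^2$. Split the function $y\mapsto B(x,y)\chi_R(y)$ by a cutoff at distance $\sqrt{sR}$ from $x$. By \eqref{eq:B} and separation, the inner part has $\eta$-integral $O(qR/s)$. The outer part has gradient $O(q/\sqrt{sR})$, so by Lemma \ref{lem:pot}(b) its integral is $O\big(q(R/s)^{3/2}\log(R/s)\big)$. Since $|\eta|(\supp\chi_{R'})\le C(R'/s)^2$,
\[
\Big|\iint B(x,y)\chi_{R'}(x)\chi_R(y)\,d\eta(x)\,d\eta(y)\Big|\le C(s/R)^{1/2}\log(R/s).
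\]
The sum over $R'\le R$ is bounded, and $B$ is symmetric. So $Q(\nu)=\|f\|^2+O(1)$, and \eqref{eq:f} gives \eqref{eq:cost}.

{\em Step 4: conclusion.} Choose $y\in B(a_k,s)$ at distance at least $cs$ from all the $a_i$. By \eqref{eq:up} and \eqref{eq:smear}, $U^\nu(y)-h\xi(y)\le\psi_k-c_n+C$. Add $y$ to $a^+$. Then \eqref{eq:cost} and \eqref{eq:gain} give
\begin{equation}\label{eq:I}
W_{n+1}-W_n\le\psi_k-c_n-\tfrac14\log n+C .
\end{equation}
Remove $a_k$ from $a^-$. Then $W_{n-1}\le W_n+\frac14\log n-(w_k+\frac12\log n)+C$. By \eqref{eq:cn} and the definition of $\psi_k$, this reads
\begin{equation}\label{eq:R}
W_n-W_{n-1}\ge\psi_k-c_{n-1}-\tfrac14\log n-C .
\end{equation}

Both inequalities hold for every $k$, and by Lemma \ref{lem:pot}(c) we may choose $k$ so as to drop $\psi_k$ from either one. Then \eqref{eq:R} is the lower bound in \eqref{eq:incr}. The upper bound is \eqref{eq:I} for $n-1$ points if $n\ge2$, and for $n=1$ it follows from $W_1=-h\xi_*+O(1)$.

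The lower bound in \eqref{eq:incr} also holds for $n+1$, by the same argument. Putting these bounds back into \eqref{eq:I} and \eqref{eq:R} gives $|\psi_k|\le C$ for all $k$. By Lemma \ref{lem:pot}(a),(c), $|\Psi^s|\le C$ on $K\cup K'$. Elsewhere $\cL\Psi^s=0$, and the maximum principle finishes the proof.
\end{proof}

To show that the transitions are sharp we need the magnetic moment of a configuration. Assume (H), and decrease $t_0$ so that $\Theta(t_0)\ge\xi_*/2$. Put $X(t)=\int\xi\,d\sigma_{\Theta(t)}$. By Lemma \ref{lem:m}, $X$ is Lipschitz with $\xi_*/2\le X'\le1$ on $[0,t_0]$. Therefore, for $n/h\le t_0$,
\begin{equation}\label{eq:X}
\partial_n\big(hX(n/h)\big)\ge\xi_*/2,\qquad \big|\partial_h\big(hX(n/h)\big)\big|\le n/h .
\end{equation}

\begin{corollary}\label{cor:moment}
Assume {\rm(H)}, with $t_0$ small enough. If $n\le t_0h/2$ and $a\in\Omega_0^n$, then
\[
\Big|\sum_i\xi(a_i)-hX(n/h)\Big|\le C\frac nh+W(a)-W_n .
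\]
\end{corollary}
\begin{proof}
We may assume $n\ge1$. Suppose first that $W(a)=W_n$. Then $K\cup K'\subset B(p,C\ell)$. Let $F$ be $\xi_*-\xi$ multiplied by a cutoff at scale $\ell$ which equals $1$ on this disc. Since $\nabla\xi(p)=0$, we have $\int|\cL F|\le C\ell^2$. Proposition \ref{prop:incr} gives $|\int F\,d(\nu_s-\sigma)|\le C\ell^2$. Also $|\int\xi\,d(\nu-\nu_s)|\le Cns^2=C\ell^2$. As $\nu_s$ and $\sigma$ have the same mass and $\ell^2=n/h$, the claim follows in this case.

For general $a$, let $a'$ and $a''$ minimize $W$ on $\Omega_0^n$ at the fields $h-1$ and $h+1$. Comparing each with $a$ at its own field gives
\[
\sum\xi(a'_i)-(W(a)-W_n)\le\sum\xi(a_i)\le\sum\xi(a''_i)+(W(a)-W_n).
\]
Now use the first case and \eqref{eq:X}.
\end{proof}

\section{From Ginzburg--Landau minimizers to point vortices}\label{sec:GL}
In this section $0\le h\le\Lambda L$, and every $o(1)$ is uniform in $h$ and in the minimizer. Assumption (H) is not used.

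\begin{proposition}\label{prop:red}
For small $\eps$, a minimizer $(u,A)$ has a finite number $N$ of zeros, all simple and of degree $+1$. There is $a\in\Omega_0^N$ such that
\begin{align}
N\lambda+W(a)&\le e_*+o(1),\label{eq:near}\\
\int_\Omega\curl A&=h\int_\Omega(1-\xi)+2\pi\sum_i\xi(a_i)+o(1).\label{eq:flux}
\end{align}
\end{proposition}

Energy expansions of this precision are proved in \cite{JS2,CJ} for maps whose vorticity is assumed to be close to well separated unit masses. For a global minimizer that property has to be established. Write $j(u)=\operatorname{Im}(\bar u\nabla u)$, $Ju=\frac12\curl j(u)$, and
\[
\cP(D)=\int_D\frac{(1-|u|^2)^2}{4\eps^2},\qquad E_\eps(u;D)=\frac12\int_D|\nabla u|^2+\cP(D).
\]
We use the following single-vortex estimates of Jerrard and Spirn, with weaker error terms than theirs. The constant $\gamma$ is that of \cite{BBH}.

\begin{theorem}[\cite{JS1}; see also \cite{JS2}]\label{thm:JS}
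There are absolute constants $\gamma,c,C$ with the following property. Let $D=B(0,\varrho)$ and $\eps\le c\varrho$. The minimum of $E_\eps(\cdot;D)$ among maps equal to $x/|x|$ on $\partial D$ is $\pi\log(\varrho/\eps)+\gamma+O(\sqrt{\eps/\varrho})$. If $u\in H^1(D;\mathbb C)$ and
\[
d:=\sup\Big\{\int\psi\,Ju-\pi\psi(0):\ \psi\in C^1_c(D),\ |\nabla\psi|\le1\Big\}\le c\varrho,
\]
then $E_\eps(u;D)\ge\pi\log(\varrho/\eps)+\gamma-C\sqrt{\eps/\varrho}-Cd/\varrho$.
\end{theorem}

We use the scales
\[
\kappa=L^{1/4},\qquad \varrho=e^{-\kappa},\qquad \alpha=L^{-20}.
\]
Thus $\varrho$ is smaller than every negative power of $L$.

\subsection{The magnetic part and the upper bound}
We work in the Coulomb gauge, so that $A=\nabla^\perp\phi$ with $\phi\in H^2\cap H^1_0$ and $\nabla^\perp=(-\partial_2,\partial_1)$. A minimizer is smooth and satisfies $|u|\le1$, $|\nabla|u||\le C/\eps$ and $|\nabla\curl A|\le|\nabla u-iAu|$ \cite[Ch.~3]{SSbook}. Its energy is at most $G_h(1,0)\le CL^2$. By elliptic regularity it follows that
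\begin{equation}\label{eq:apriori}
\|A\|_\infty\le CL,\qquad E_\eps(u;\Omega)\le CL^2 .
\end{equation}
For any pair satisfying \eqref{eq:apriori}, expanding the square gives
\begin{equation}\label{eq:split}
G_h=E_\eps(u;\Omega)+2\int\phi\,Ju+\mathcal M(\phi)+O(\eps L^3),
\end{equation}
where $\mathcal M(\phi)=\frac12\int|\nabla\phi|^2+(\Delta\phi-h)^2$.

Let $g_0$, $U_0^\mu$ and $\|\mu\|_0$ be the analogues of $g$, $U^\mu$ and $\|\mu\|$ for $-\Delta$, and let $J_0=\frac12\int\xi$. We have $\mathcal M(-h\xi+\chi)=h^2J_0+\frac12\int|\nabla\chi|^2+|\Delta\chi|^2$ for $\chi\in H^2\cap H^1_0$. Hence
\begin{equation}\label{eq:mag}
\min_\phi\Big(2\pi\int\phi\,d\mu+\mathcal M(\phi)\Big)=h^2J_0-2\pi h\int\xi\,d\mu+\pi\|\mu\|^2-\pi\|\mu\|_0^2 .
\end{equation}
The minimum is attained at $\phi=-h\xi+U^\mu-U_0^\mu$, whose gradient is bounded by $C(h+|\mu|(\Omega))$.

Let $a\in\Omega_0^n$ attain $e_*$. By Corollary \ref{cor:rough}, $n\le CL$ and the points are $cL^{-1/2}$-separated. Let $\mu$ be the sum of the uniform probability measures on the circles $\partial B(a_i,\varrho)$. Outside the discs, take $u$ of modulus one with $j(u)=-\nabla^\perp U_0^\mu$. Its energy there is at most $\pi\|\mu\|_0^2$. Near $a_i$ it has the form $e^{i\vartheta}(x-a_i)/|x-a_i|$, where $\vartheta$ extends smoothly to the disc with $|\nabla\vartheta|\le CL^2$. Inside the disc, take $e^{i\vartheta}$ times the minimizer of Theorem \ref{thm:JS}. The factor $e^{i\vartheta}$ changes its energy by $O(\varrho L^4)$.

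Now $Ju$ is supported in the discs, and each disc has $\int Ju=\pi$ and $\int|Ju|\le CL$. Take the optimal $\phi$ in \eqref{eq:mag}. Since
\[
\|\mu\|^2=\sum_{i\ne j}g(a_i,a_j)+\sum_i\big(\kappa+S(a_i,a_i)\big)+o(1),
\]
we obtain from \eqref{eq:split} that
\begin{equation}\label{eq:UB}
\min G_h\le h^2J_0+2\pi e_*+o(1).
\end{equation}

\subsection{The lower bound}
From now on $(u,A)$ is a minimizer. Each point where $|u|\le1-\alpha$ is the center of a disc of radius $c\alpha\eps$ on which $\cP\ge c\alpha^4$. So these points are covered by finitely many discs of total radius at most $C\eps L^2\alpha^{-3}$. We apply the ball growth of Jerrard and Sandier \cite{Je,Sa}, \cite[Ch.~4]{SSbook}. When the total radius has grown by a factor $q$, it provides disjoint discs, and each of those contained in $\Omega$ carries Dirichlet energy of $u/|u|$ at least $\pi|\deg|\log q$ outside the initial discs.

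We obtain disjoint closed discs $B_l$, of total radius at most $\alpha\varrho$, which cover $\{|u|\le1-\alpha\}$. Let $d(B_l)$ be the degree of $u$ on $\partial B_l$ if $B_l\subset\Omega$, and $0$ otherwise. Then
\begin{equation}\label{eq:balls}
E_\eps(u;B_l\cap\Omega)\ge\pi|d(B_l)|\big(\log(\varrho/\eps)-C\log L\big).
\end{equation}
Place $|d(B_l)|$ unit charges, with the sign of $d(B_l)$, at the center of $B_l$. This gives a signed configuration $\nu=\sum_{i=1}^Nd_i\delta_{a_i}$ with $d_i=\pm1$ and $N\le CL$. We shall see that this $N$ is the number of zeros.

For Lipschitz $\psi$ vanishing on $\partial\Omega$ we have the Jacobian estimate
\begin{equation}\label{eq:jac}
\Big|\int\psi\,Ju-\pi\int\psi\,d\nu\Big|\le C\alpha L^2\big(\|\nabla\psi\|_2+\varrho\|\nabla\psi\|_\infty\big).
\end{equation}
Indeed, let $\tilde u=u/\max(|u|,1-\alpha)$. Then $|j(\tilde u)-j(u)|\le C\alpha|\nabla u|$. Moreover $J\tilde u$ vanishes off the discs, $|J\tilde u|\le C|\nabla u|^2$, and $\int_{B_l}J\tilde u=\pi d(B_l)$ when $B_l\subset\Omega$. On each disc $\psi$ oscillates by at most $2\alpha\varrho\|\nabla\psi\|_\infty$, and \eqref{eq:jac} follows.

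\begin{definition}
A charge of a signed configuration is {\bf good} if it is positive, lies in $\Omega_0$, and has no other charge within distance $\varrho/\alpha$. Otherwise it is {\bf bad}. We write $\nu=\nu_g+\nu_b$ accordingly, and $N_b$ is the number of bad charges.
\end{definition}

Bad charges may be arbitrarily close to each other and to $\partial\Omega$. We regularize them with the Dirichlet heat kernel $p_t$, for which $0\le p_t(x,y)\le(4\pi t)^{-1}e^{-|x-y|^2/4t}$. Let $P=e^{\varrho^2\Delta}$, and let
\[
g_\varrho(x,y)=2\pi\int_0^\infty e^{-t}p_{t+2\varrho^2}(x,y)\,dt
\]
be the mutual energy of $P\delta_x$ and $P\delta_y$. It is a supersolution of $\cL$ in each variable, and $g_\varrho\le\kappa+C$. For $x\in\Omega_0$, comparison with the free heat kernel gives
\begin{gather*}
g_\varrho(x,y)=-\log(\varrho+|x-y|)+O(1),\qquad g_\varrho(x,x)=\kappa+\kappa_0+S(x,x)+O(\varrho),\\
g_\varrho(x,y)=g(x,y)+O(\varrho)\quad\text{if }|x-y|\ge\varrho/\alpha,
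\end{gather*}
where $\kappa_0$ is an absolute constant. For a signed configuration define
\[
\cE(\nu)=\tfrac12\|P\nu\|^2-h\int\xi\,d\nu+N\Big(\lambda-\frac{\kappa+\kappa_0}2\Big)-C_1N_b\log L,
\]
with a constant $C_1$ fixed in the next lemma. If $N_b=0$ and $N\le CL$, then $\cE(\nu)=N\lambda+W(a)+o(1)$.

Let $D$ be the disjoint union of the discs $B(a_i,\varrho)$ around the good charges and of the discs $B_l$ carrying bad charges. For a good charge put
\[
\Sigma_i=E_\eps(u;B(a_i,\varrho))-\pi\log(\varrho/\eps)-\gamma .
\]
By \eqref{eq:jac}, Theorem \ref{thm:JS} applies in this disc with $d\le C\alpha L^2\varrho$. So $\Sigma_i\ge-L^{-10}$.

\begin{lemma}\label{lem:LB}
If $C_1$ is large enough, then
\[
\min G_h\ge h^2J_0+2\pi\cE(\nu)+\cP(\Omega\setminus D)+\sum_{\rm good}\Sigma_i-o(1).
\]
\end{lemma}
\begin{proof}
Let $\mu_g$ be the sum of the uniform probability measures on the circles $\partial B(a_i,\varrho)$ around the good charges. Put $\mu=\mu_g+P\nu_b$, $\psi=U_0^\mu$ and $Z=-\nabla^\perp\psi$. Then $\|Z\|_2\le CL\sqrt\kappa$ and $|Z|\le CL/\varrho$. Inside the good discs $|Z|\le CL\alpha/\varrho$, because a uniformly charged circle creates no free-space field inside itself. The other discs of $D$ have total area at most $\pi(\alpha\varrho)^2$. By \eqref{eq:apriori} and the Cauchy--Schwarz inequality, $\int_D|Z||j(u)|=o(1)$.

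Off $D$ we use $\frac12|\nabla u|^2\ge Z\cdot j(u)-\frac12|Z|^2$. With \eqref{eq:jac} this gives
\[
\frac12\int_{\Omega\setminus D}|\nabla u|^2\ge2\pi\int\psi\,d\nu-\pi\|\mu\|_0^2-o(1)
=\pi\|\mu\|_0^2+2\pi\int U_0^{\nu-\mu}d\mu-o(1).
\]

We claim that the last integral is at least $-o(1)$. The potential of $\nu_g-\mu_g$ is $\sum_{\rm good}\log^+(\varrho/|x-a_i|)$. It vanishes on $\supp\mu_g$, and its integral against $P\nu_b$ is $o(1)$ by the Gaussian bound. The potential of $\nu_b-P\nu_b$ is $2\pi\int_0^{\varrho^2}e^{t\Delta}\nu_b\,dt$. Its integral against $\mu_g$ is $o(1)$ for the same reason, and its integral against $P\nu_b$ is
\[
2\pi\int_{\varrho^2}^{2\varrho^2}\iint p_t\,d\nu_b\,d\nu_b\,dt\ge0 .
\]
This proves the claim. Adding the energy in $D$ and using \eqref{eq:balls}, we get
\begin{align*}
E_\eps(u;\Omega)\ge{}&\pi\|\mu\|_0^2+2\pi N(\lambda-\kappa/2)-CN_b\log L\\
&+\cP(\Omega\setminus D)+\sum_{\rm good}\Sigma_i-o(1).
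\end{align*}

If $F$ is Lipschitz and vanishes on $\partial\Omega$, then $|PF-F|\le C\varrho\|\nabla F\|_\infty$. So, by \eqref{eq:jac}, $2\int\phi\,Ju=2\pi\int\phi\,d\mu+o(1)$, and also $h\int\xi\,d\mu=h\int\xi\,d\nu+o(1)$. A good charge interacts with any other charge through $g+O(\varrho)$ under either regularization. Hence $\|\mu\|^2=\|P\nu\|^2-\kappa_0(N-N_b)+o(1)$. The lemma now follows from \eqref{eq:split} and \eqref{eq:mag}.
\end{proof}

\subsection{Elimination of the bad charges}
\begin{lemma}\label{lem:bad}
For small $\eps$, a signed configuration with $N\le CL$ and $\cE(\nu)\le e_*+\frac12$ has no bad charge.
\end{lemma}
\begin{proof}
We show that if there is a bad charge, then $\cE$ can be lowered by at least $1$ without increasing $N$. Since $\cE\ge-CL^2$, repeating this must end at a configuration with $N_b=0$ and $\cE\le e_*-\frac12$. That contradicts the definition of $e_*$.

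Let $\sigma^*=h\sigma_{\lambda/h}$, with $\sigma^*=0$ if $h=0$, and let $\Phi=U^{\sigma^*}-h\xi$. Then $\Phi=-\lambda$ on $\supp\sigma^*$, and
\[
\max(-\lambda,-h\xi)\le\Phi\le0,
\]
the upper bound because $2\pi\sigma^*\le h\,dx$. Averaging $n\lambda+W$ over a Poisson process of intensity $\sigma^*$ gives $e_*\le-\frac12\|\sigma^*\|^2+CL$. On the other hand,
\[
\cE(\nu)=-\tfrac12\|\sigma^*\|^2+\tfrac12\|P\nu-\sigma^*\|^2+\sum_i\big(\lambda+d_i\Phi(a_i)\big)+O(\kappa L),
\]
and the terms of the sum are nonnegative. So $\|P\nu-\sigma^*\|^2\le C\kappa L$. Pairing with $P\delta_x$, whose squared norm is at most $\kappa+C$, we get
\[
\sum_jd_jg_\varrho(x,a_j)-h\xi(x)=\Phi(x)+O(L^{3/4})\qquad\text{in }\Omega.
\]

Removing or moving one charge lowers $N_b$ by at most $7$. Indeed, the other charges that become good lie within $\varrho/\alpha$ of its old position, and they are more than $\varrho/\alpha$ apart from each other. Hence removing the charge $i$ lowers $\cE$ by at least $\lambda+d_i\Phi(a_i)-CL^{3/4}$. This exceeds $1$ if $d_i=-1$. It also exceeds $1$ if $a_i\notin\Omega_0$, since then $h\xi(a_i)\le L/16$.

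In the remaining case all charges are positive and lie in $\Omega_0$, and two of them satisfy $|a_1-a_2|\le\varrho/\alpha$. Then $g_\varrho(a_1,a_2)\ge\kappa-C\log L$. Move $a_1$ to a uniformly random point of $B(a_1,L^{-3})$. Its mean interaction with $a_2$ becomes at most $C\log L$. By the supersolution property, its mean interaction with each other charge increases by at most $C\kappa L^{-6}$. Its self-energy and $h\xi(a_1)$ change by $O(1)$. So for some position $\cE$ drops by at least $\kappa-C\log L>1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
By \eqref{eq:UB} and Lemma \ref{lem:LB}, $\cE(\nu)\le e_*+o(1)$. By Lemma \ref{lem:bad} all charges are good, and \eqref{eq:near} follows. Since now $\cE(\nu)\ge e_*-o(1)$, we also get
\begin{equation}\label{eq:surplus}
\cP(\Omega\setminus D)=o(1),\qquad \max_i\Sigma_i\le o(1).
\end{equation}

Varying $A$ in the direction $\nabla^\perp\xi$ gives
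\[
\int(\curl A-h)(\xi-1)=\int\big(j(u)-|u|^2A\big)\cdot\nabla^\perp\xi
=-2\int\xi\,Ju+\int\xi\curl A+o(1).
\]
With \eqref{eq:jac}, this is \eqref{eq:flux}.

It remains to count the zeros. By $|\nabla|u||\le C/\eps$, a zero outside $D$ would give $\cP(\Omega\setminus D)\ge c$, so there is none. Each $B(a_i,\varrho)$ contains a zero, because the disc $B_l$ centered at $a_i$ has degree one. To see that it contains only one, we vary $\eps$ in the manner of Struwe \cite{St}. Apply Theorem \ref{thm:JS} to $E_{2\eps}=E_\eps-\frac34\cP$ in $B(a_i,\varrho)$. With \eqref{eq:surplus} this gives
\begin{equation}\label{eq:P}
\cP(B(a_i,2\varrho))\le\tfrac43\pi\log2+o(1)<0.93\,\pi .
\end{equation}

Let $\eps\to0$ along any sequence, and rescale $u$ by $\eps$ around a zero. By \eqref{eq:apriori} and elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to an entire solution of $-\Delta u_0=u_0(1-|u_0|^2)$ with $u_0(0)=0$. By \eqref{eq:P} its potential energy $\frac14\int(1-|u_0|^2)^2$ is less than $\pi$. A finite potential energy equals $\frac\pi2$ times the square of the degree at infinity \cite{BMR}. So the degree is $\pm1$ and the potential energy is $\pi/2$. By Mironescu's theorem \cite{Mi}, $u_0$ is then the radial vortex, up to a phase and conjugation. Its only zero is simple.

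It follows that, for small $\eps$, all zeros of $u$ are simple. Two zeros in the same disc would be at distance $\gg\eps$ and would carry potential energy $\pi-o(1)$, contrary to \eqref{eq:P}. So each disc contains exactly one zero, and its degree is $+1$.
\end{proof}

\section{The critical fields}\label{sec:end}
Let $h\ge L/2$, and let $N$ be the number of zeros of a minimizer. Put
\[
F_n(h)=\frac L2-h\,\Theta\Big(\frac{n-1}h\Big)-\frac14\log n=\frac L2-c_{n-1}-\frac14\log n .
\]
By \eqref{eq:near}, $N\lambda+W_N\le n\lambda+W_n+o(1)$ for all $n\ge0$, and we use this for $n=N\pm1$. Suppose that the positive part of $[(N-1)/h,(N+2)/h]$ lies in an admissible interval. Then Proposition \ref{prop:incr} gives
\begin{equation}\label{eq:F}
F_{N+1}(h)\ge-C,\qquad\text{and}\qquad F_N(h)\le C\ \text{ if }N\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Part (a) follows from Proposition \ref{prop:red}, Corollary \ref{cor:rough} and the Lipschitz continuity of $m$.

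In both cases of (b), part (a) and Lemma \ref{lem:geo} show that \eqref{eq:F} holds with uniform constants. If $N\ge1$, then $N\le Ch$ and the second inequality of \eqref{eq:F} give $c_{N-1}\ge h\theta_h-C$. The first inequality and \eqref{eq:cn} give
\[
c_{N+1}\le\frac L2-\frac14\log(N+1)-\frac12\log\frac h{N+1}+C\le h\theta_h+C .
\]
Since $hm(c_n/h)=n$, and $m$ is nonincreasing and Lipschitz, \eqref{eq:count} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Lambda=1/\xi_*$ and a small $\delta>0$. The constants below do not depend on $\delta$. Define $h^*<\Lambda L$ by $h^*m(L/(2h^*))=2\delta L$. By Proposition \ref{prop:red} and Corollary \ref{cor:rough}, minimizers have $N\le3\delta L$ for $h\le h^*$, and $N>\delta L+1$ for $h=h^*$. For $L/2\le h\le h^*$ we thus have $N/h\le6\delta$, so \eqref{eq:F} and Corollary \ref{cor:moment} apply.

{\em The number of zeros is monotone.} Take minimizers $(u,A)$ and $(u',A')$ at fields $h<h'\le h^*$, with $N$ and $N'$ zeros. We claim that $N\le N'$. By inserting intermediate fields we may assume $h'-h\le\delta$. We may also assume $N\ge1$, so that $h>L/2$. Adding the inequalities $G_h(u,A)\le G_h(u',A')$ and $G_{h'}(u',A')\le G_{h'}(u,A)$ gives $\int\curl A\le\int\curl A'$. By \eqref{eq:flux},
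\[
\sum\xi(a_i)-\sum\xi(a_i')\le C\delta+o(1).
\]
If $N>N'$, then by \eqref{eq:near}, Corollary \ref{cor:moment} and \eqref{eq:X} the left side is at least $\xi_*/2-C\delta-o(1)$. This is impossible for small $\delta$.

{\em The critical fields.} For $1\le n\le\bar n+1$, let $H_n$ be the infimum of the fields $h\le h^*$ at which some minimizer has at least $n$ zeros. By Corollary \ref{cor:rough}, $H_n>L/2$. Every minimizer has $N<n$ for $h<H_n$ and, by monotonicity, $N\ge n$ for $H_n<h\le h^*$. So $N=n$ on $(H_n,H_{n+1})$.

By \eqref{eq:cn}, for $L/2\le h\le h^*$ and $1\le n\le4\delta L$,
\begin{equation}\label{eq:dF}
F_{n+1}(h)-F_n(h)=\tfrac12\log(L/n)+O(1),
\end{equation}
which is positive if $\delta$ is small. Hence \eqref{eq:F} gives $F_n(h)\le C$ whenever $N\ge n$, and $F_n(h)\ge-C$ whenever $N<n$. Both cases occur arbitrarily close to $H_n$. So $F_n(H_n)=O(1)$, which is \eqref{eq:Hn}.

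Finally, \eqref{eq:Theta} gives $\Theta(t)=\xi_*-\frac t2\log(1/t)+O(t)$. With $t=n/h$ we find
\[
\partial_hF_{n+1}=-\Theta(t)+t\,\Theta'(t)=-\xi_*+O(n/L).
\]
By \eqref{eq:dF}, $F_{n+1}(H_n)=\frac12\log(L/n)+O(1)$, whereas $F_{n+1}(H_{n+1})=O(1)$. This proves \eqref{eq:gap}. Its right side is positive for $n\le\delta L$ when $\delta$ is small, so the sequence $H_n$ is strictly increasing.
\end{proof}

\section{Conclusion and generalizations}
\begin{itemize}
\item When $n$ is comparable with $L$, the spacing \eqref{eq:gap} is of the same order as our error term. This is why $\delta$ has to be small. We do not know whether several vortices can enter at once at higher fields. By Theorem \ref{thm:count}(b), at regular levels the size of any such jump is bounded independently of $\eps$.

\item Assumption (H) enters through the shape and the capacity of a small droplet. At a degenerate maximum one expects a thin droplet, to which the cone construction would have to be adapted. With several maxima the clusters compete for the next vortex. Close to the first critical field, only Theorem \ref{thm:count}(a) is proved in these cases.

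\item Proposition \ref{prop:incr} concerns point charges alone. Besides the increments of the minimal energy, it shows that the smeared potential of an optimal configuration differs from the mean-field potential by a bounded amount, up to and across the edge of the droplet. We expect the argument to apply to weighted Fekete points with nonconstant density, but we have not carried this out.
\end{itemize}

\appendix
\section{Geometry of the droplet}\label{app}
We prove Lemma \ref{lem:geo} by the directional monotonicity method for obstacle problems; see \cite{Caf,PSU}. By \eqref{eq:mf},
\[
\Delta\zeta_\theta=(\zeta_\theta+1-\theta)\mathbf 1_{\{\zeta_\theta>0\}}.
\]

Assume (H), let $t$ be small and let $\theta=\Theta(t)$. The measure $\sigma_\theta$ has bounded density and mass $t$, so $|\nabla U_\theta|\le C\sqrt t$. In a fixed disc about $p$, the radial derivative of $\zeta_\theta$ is therefore at least $c|x-p|-C\sqrt t$. Outside that disc $\zeta_\theta\ge\theta-\xi\ge c$. Hence
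\begin{equation}\label{eq:far}
\zeta_\theta(x)\ge c|x-p|^2\qquad\text{for }|x-p|\ge C\sqrt t .
\end{equation}
This gives $K_\theta\subset B(p,C\sqrt t)$ and (G1). Near a regular level, (G1) is trivial.

For (G2) and (G3) it suffices to find a uniform $b$ along a subsequence of any sequence of levels $\theta_k$ which tends to a regular level, or which tends to $\xi_*$ from below. In the first case put $u_k=\zeta_{\theta_k}$ and $q_k=1$. In the second put $q_k=m(\theta_k)$ and $u_k(y)=\zeta_{\theta_k}(p+\sqrt{q_k}\,y)/q_k$. Then
\[
\Delta u_k=(q_ku_k+1-\theta_k)\mathbf 1_{\{u_k>0\}},
\]
and a subsequence converges in $C^1_{\rm loc}$ to some $u_\infty$. We have the usual nondegeneracy:
\begin{equation}\label{eq:nondeg}
\sup_{B(y,d)}u_k\ge cd^2\qquad\text{if }u_k(y)>0 .
\end{equation}

In the second case, $u_\infty\ge0$ is an entire solution of $\Delta u_\infty=(1-\xi_*)\mathbf 1_{\{u_\infty>0\}}$ with quadratic growth. Its zero set is compact by \eqref{eq:far}, and it has area at least $2\pi$, as do the zero sets of the $u_k$. Such solutions are convex, and the free boundary is smooth wherever the zero set has positive density \cite{Caf,PSU}. So in both cases $K_\infty=\{u_\infty=0\}$ is compact and smoothly bounded.

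Let $y_0\in\partial K_\infty$, with outer normal $e_0$. Near $y_0$, the function $u_\infty$ grows quadratically in the normal direction. So there is $r_0>0$ such that $\partial_eu_\infty-u_\infty\ge0$ on $B(y_0,2r_0)$ for all unit vectors $e$ with $e\cdot e_0\ge\frac12$. Thus $w=\partial_eu_k-u_k\ge-o(1)$ there.

Suppose that $w(y_1)<0$ for some $y_1\in B(y_0,r_0)$. On the open set $\{w<0\}\cap B(y_1,r_0)$ we have $u_k>0$ and $\Delta w=q_kw-(1-\theta_k)\le-(1-\xi_*)$. So the function
\[
w+\tfrac14(1-\xi_*)|y-y_1|^2
\]
is superharmonic on this set. It is negative at $y_1$ and, for large $k$, nonnegative on the boundary. This is impossible. Hence for large $k$ the function $u_k$ is nondecreasing on $B(y_0,r_0)$ in all the directions $e$ above.

Cover $\partial K_\infty$ by finitely many of the discs $B(y_0,r_0/4)$. At zeros of $u_k$ in these discs, monotonicity gives the cones required in (G2). For large $k$ all other zeros lie in a fixed compact subset of the interior of $K_\infty$. By \eqref{eq:nondeg}, $u_k$ vanishes on a fixed neighborhood of that set. This proves (G2).

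Finally let $y\in B(y_0,r_0/4)$ be at distance $d>0$ from $\{u_k=0\}$. For large $k$ we have $d\le r_0/2$. By monotonicity and \eqref{eq:nondeg},
\[
u_k(y)\ge\sup_{B(y-de_0/2,\,d/4)}u_k\ge cd^2 .
\]
Away from $K_\infty$, the same bound follows from uniform convergence in the first case, and from locally uniform convergence and \eqref{eq:far} in the second. This proves (G3). \qed

\begin{thebibliography}{99}

\bibitem{BBH}
F.~Bethuel, H.~Brezis, and F.~H\'elein.
\newblock {\em Ginzburg--Landau vortices}.
\newblock Birkh\"auser, Boston, 1994.

\bibitem{BMR}
H.~Brezis, F.~Merle, and T.~Rivi\`ere.
\newblock Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\mathbb R^2$.
\newblock {\em Arch. Rational Mech. Anal.}, 126:35--58, 1994.

\bibitem{Caf}
L.~A. Caffarelli.
\newblock The obstacle problem revisited.
\newblock {\em J. Fourier Anal. Appl.}, 4:383--402, 1998.

\bibitem{CF}
L.~A. Caffarelli and A.~Friedman.
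\newblock Convexity of solutions of semilinear elliptic equations.
\newblock {\em Duke Math. J.}, 52:431--456, 1985.

\bibitem{CJ}
A.~Contreras and R.~L. Jerrard.
\newblock Local minimizers with unbounded vorticity for the 2d Ginzburg--Landau functional.
\newblock arXiv:1911.06914.

\bibitem{DM}
J.~Dolbeault and R.~Monneau.
\newblock Convexity estimates for nonlinear elliptic equations and application to free boundary problems.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 19:903--926, 2002.

\bibitem{Je}
R.~L. Jerrard.
\newblock Lower bounds for generalized Ginzburg--Landau functionals.
\newblock {\em SIAM J. Math. Anal.}, 30:721--746, 1999.

\bibitem{JS1}
R.~L. Jerrard and D.~Spirn.
\newblock Refined Jacobian estimates for Ginzburg--Landau functionals.
\newblock {\em Indiana Univ. Math. J.}, 56:135--186, 2007.

\bibitem{JS2}
R.~L. Jerrard and D.~Spirn.
\newblock Refined Jacobian estimates and Gross--Pitaevsky vortex dynamics.
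\newblock {\em Arch. Ration. Mech. Anal.}, 190:425--475, 2008.

\bibitem{LS}
T.~Lebl\'e and S.~Serfaty.
\newblock Fluctuations of two dimensional Coulomb gases.
\newblock {\em Geom. Funct. Anal.}, 28:443--508, 2018.

\bibitem{Mi}
P.~Mironescu.
\newblock Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I}, 323:593--598, 1996.

\bibitem{PSU}
A.~Petrosyan, H.~Shahgholian, and N.~Uraltseva.
\newblock {\em Regularity of free boundaries in obstacle-type problems}.
\newblock American Mathematical Society, Providence, RI, 2012.

\bibitem{RNS}
S.~Rota~Nodari and S.~Serfaty.
\newblock Renormalized energy equidistribution and local charge balance in 2D Coulomb systems.
\newblock {\em Int. Math. Res. Not.}, 2015(11):3035--3093, 2015.

\bibitem{Sa}
E.~Sandier.
\newblock Lower bounds for the energy of unit vector fields and applications.
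\newblock {\em J. Funct. Anal.}, 152:379--403, 1998.

\bibitem{SS00}
E.~Sandier and S.~Serfaty.
\newblock A rigorous derivation of a free-boundary problem arising in superconductivity.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 33:561--592, 2000.

\bibitem{SSbook}
E.~Sandier and S.~Serfaty.
\newblock {\em Vortices in the magnetic Ginzburg--Landau model}.
\newblock Birkh\"auser, Boston, 2007.

\bibitem{SS12}
E.~Sandier and S.~Serfaty.
\newblock From the Ginzburg--Landau model to vortex lattice problems.
\newblock {\em Comm. Math. Phys.}, 313:635--743, 2012.

\bibitem{Se}
S.~Serfaty.
\newblock Local minimizers for the Ginzburg--Landau energy near critical magnetic field, I and II.
\newblock {\em Commun. Contemp. Math.}, 1:213--254 and 295--333, 1999.

\bibitem{St}
M.~Struwe.
\newblock On the asymptotic behavior of minimizers of the Ginzburg--Landau model in 2 dimensions.
\newblock {\em Differential Integral Equations}, 7:1613--1624, 1994.

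\end{thebibliography}
\end{document}
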